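\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Volumes, annuli and the effective cone]{Weil-Petersson volumes, separating annuli and the effective cone of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cone of pseudoeffective divisors on the moduli space of stable curves of genus $g$, up to a factor independent of $g$. It lies between two explicit simplicial cones. The greatest order of vanishing, per unit weight, of a Teichm\"uller modular form along the boundary divisor $\Delta_j$, $j\geq1$, is comparable to $j^2\log^2(g/j)$, and a single form vanishes to these orders along all $\Delta_j$ at once. When $j=o(g)$ and $j=g^{1-o(1)}$ we find the asymptotic constant, which is $1/(3\pi^2)$. The forms are produced from Weil-Petersson volumes. The matching obstructions come from annuli which cut off a subsurface of any prescribed genus from a hyperbolic surface of large systole.
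\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The effective divisors on the moduli space $\Mbar_g$ of complex stable curves govern its birational geometry. Harris and Mumford \cite{HMu} used one such divisor to prove that $\Mbar_g$ is of general type for large odd $g$. Harris and Morrison \cite{HMo} studied the cone of all of them through its intersection with a plane, which is recorded by a number called the slope. Bakker and Grushevsky \cite{BGr} recently showed that the slope has order $(\log g)^{-2}$. The cone itself has dimension $\lfloor g/2\rfloor+2$, and its description is a long-standing problem, surveyed in \cite{CFM}. Here we describe the whole cone, in every genus $g\geq3$, up to an absolute constant factor.

For $g\geq 3$ the Picard group of the stack $\Mbar_g$ is freely generated by the Hodge class $\lambda$ and the classes $\delta_j$ of the boundary divisors $\Delta_j$, $0\leq j\leq g/2$, see \cite{ACo}. The general point of $\Delta_0$ is an irreducible nodal curve, and that of $\Delta_j$, $j\geq1$, has components of genus $j$ and $g-j$. We write a real divisor class as
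\begin{equation}\label{class}
D=a\lambda-\sum_{0\leq j\leq g/2}b_j\delta_j .
\end{equation}
It is \emph{pseudoeffective} if it is a limit of effective classes. A \emph{Teichm\"uller modular form} of weight $\wt f=a>0$ is a non-zero section $f$ of $\lambda^{a}$. Let $\ord_jf$ be its order of vanishing along $\Delta_j$. The extent of the pseudoeffective cone in the direction of $-\delta_j$ is
\[
\beta_j(g):=\sup_f\frac{\ord_jf}{\wt f}.
\]
When $g+1$ is composite, the Brill-Noether divisors \cite{HMu,EHa} give $\beta_j(g)\geq j(g-j)/(g+3)$, and \cite{BGr} gives $\beta_j(g)\geq c\log^2g$. For the middle divisor these bounds are at most linear in $g$. The simplest case of our results is that the true order is quadratic.

\begin{theorem}\label{middle}
There are absolute constants $c,C>0$ such that for all $g\geq3$
\[
cg^2\leq\beta_{\lfloor g/2\rfloor}(g)\leq Cg^2 .
\]
\end{theorem}

To treat all of the boundary divisors together, put
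\[
w_0:=\log g,\qquad w_j:=j\log(g/j),\quad 1\leq j\leq g/2 .
\]

\begin{theorem}\label{cone}
There are absolute constants $c,C>0$ such that the following hold for all $g\geq3$ and every class \eqref{class} on $\Mbar_g$.
\begin{enumerate}
\item[(i)] If $a\geq0$ and $b_j\leq c\,a\,w_j^2$ for all $j$, then $D$ is pseudoeffective.
\item[(ii)] If $D$ is pseudoeffective, then $a\geq0$ and $b_j\leq C\,a\,w_j^2$ for all $j$.
\end{enumerate}
\end{theorem}

Thus $\beta_j(g)$ is comparable to $w_j^2$, and up to a constant factor there is no competition between vanishing along different boundary divisors. Dually, Theorem~\ref{cone} describes the cone of moving curves, see Corollary~\ref{curves}.

The picture behind the proof is that vanishing along $\Delta_j$ to order about $L^2$ per unit weight pushes the maximum of a modular form away from surfaces on which a geodesic shorter than $L$ cuts off genus $j$. A volume count shows that this can be afforded when $L$ is a small multiple of $w_j$. A geometric construction shows that it cannot when $L$ is a large multiple of $w_j$. In one range of $j$ the two estimates meet.

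\begin{theorem}\label{constant}
For every $\eps\in(0,1)$ there is $\eta>0$ such that the following hold for all sufficiently large $g$.
\begin{enumerate}
\item[(i)] The class $\displaystyle\lambda-\frac{1-\eps}{3\pi^2}\sum_{1/\eta\leq j\leq\eta g}w_j^2\,\delta_j$ is big.
\item[(ii)] $\displaystyle\beta_j(g)\leq\frac{1+\eps}{3\pi^2}\,w_j^2$ whenever $g^{1-\eta}\leq j\leq\eta g$.
\end{enumerate}
In particular, if $j/g\to0$ and $\log j/\log g\to1$, then
\[
\beta_j(g)\sim\frac{j^2\log^2(g/j)}{3\pi^2}.
\]
\end{theorem}

Outside this range of $j$ we determine $\beta_j(g)$ only up to a constant factor, and we do not identify the extremal rays of the cone.

Two methods used below are taken from \cite{BGr}. The first, which goes back to Tai \cite{Tai}, bounds the loss of volume caused by vanishing along the boundary. The second tests a divisor against a plumbing disk. The bounds for $\delta_0$ in Theorem~\ref{cone} are those of \cite{BGr}, and we quote their lower bound. Their upper bound uses the non-separating annuli of Buser and Sarnak \cite{BSa}.

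The main new ingredients are the construction of separating annuli of prescribed genus in Propositions~\ref{annuli} and~\ref{sharpannuli}, and Lemma~\ref{finetest}, which gains a factor of four in the plumbing test for such annuli. Short separating loops with no control of the genus were found by Sabourau \cite{Sab}, and short homologically independent loops by Balacheff, Parlier and Sabourau \cite{BPS}. Separating geodesics on random surfaces were studied in \cite{MirGro,NWX}, using the same products of volumes that appear here.

Section~\ref{back} relates orders of vanishing to Weil-Petersson volumes and to moduli of annuli, and reduces the construction of annuli to a problem about graphs. Theorems~\ref{middle},~\ref{cone} and~\ref{constant} are proven in Section~\ref{proofs}. In Section~\ref{calc} we locate the Brill-Noether divisors in the cone and calculate the dual cone.

\section{Modular forms, volumes and annuli}\label{back}

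Throughout, $c$ and $C$ denote positive constants which may change from line to line. They and all implied constants are absolute, unless a dependence is shown by a subscript. We put $n=3g-3$, and $\sys X$ denotes the systole of a hyperbolic surface $X$. Concavity of $x\log(g/x)$ gives
\begin{equation}\label{wlower}
w_j\geq\max(\log g,\ j\log2).
\end{equation}
Hence for each fixed $\gamma>0$
\begin{equation}\label{wsum}
\sum_j w_j^2e^{-\gamma w_j}\longrightarrow0\quad\text{as }g\to\infty .
\end{equation}

\subsection{Teichm\"uller modular forms}
A power of $\lambda$ is pulled back from an ample line bundle on the normalised Satake compactification, whose boundary has codimension two for $g\geq3$. So a non-zero section of $\lambda^a$ over $\cM_g$ exists only if $a\geq0$, it extends to $\Mbar_g$, and it is constant if $a=0$. An effective divisor of integral class \eqref{class} gives such a section $f$, with $\ord_jf\geq b_j$. Passing to limits,
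\begin{equation}\label{reduce}
D\text{ pseudoeffective}\quad\Longrightarrow\quad a\geq0\ \text{ and }\ b_j\leq a\,\beta_j(g)\ \text{ for all }j .
\end{equation}
The class $\kappa=12\lambda-\sum\delta_j$ is ample. Therefore, for fixed $g$, each $\beta_j(g)$ is finite, as one sees by intersecting with $\kappa^{n-1}$, and $\lambda-c_g\sum w_j^2\delta_j$ is big for some $c_g>0$. It is thus enough to prove Theorems~\ref{middle} and~\ref{cone} for large $g$.

\subsection{Weil-Petersson volumes}
By \cite{MirWei}, the Weil-Petersson volumes of the moduli spaces of closed surfaces, and of surfaces with one geodesic boundary of length $L$, are
\[
V_g=\int_{\Mbar_g}e^{2\pi^2\kappa},\qquad
V_{j,1}(L)=\int_{\Mbar_{j,1}}e^{2\pi^2\kappa+\frac12L^2\psi}.
\]
The second is a polynomial of degree $6j-4$ with non-negative coefficients. Write $V_{j,1}=V_{j,1}(0)$. We use the bound \cite[Lemma 3.2]{MirGro}
\begin{equation}\label{expbound}
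V_{j,1}(L)\leq e^{L/2}V_{j,1},
\end{equation}
and the following consequence of the asymptotics of Mirzakhani and Zograf \cite{MZo}:
\[
V_g\asymp\frac{(2g-3)!\,(4\pi^2)^{2g}}{\sqrt g},\qquad
V_{j,1}\asymp\frac{(2j-2)!\,(4\pi^2)^{2j}}{\sqrt j}.
\]
For $1\leq j\leq g/2$ we have $\binom{2g-4}{2j-2}\geq(g/j)^{2j-2}$, so
\begin{equation}\label{product}
\frac{V_{j,1}V_{g-j,1}}{V_g}\leq\frac Cg\binom{2g-4}{2j-2}^{-1}
\leq C\Big(\frac jg\Big)^{2j-1}=Ce^{-(2-1/j)w_j}.
\end{equation}

The next lemma is the argument of \cite[\S2.4]{BGr}, with a separate parameter for each divisor.

\begin{lemma}\label{big}
Let $L_j\geq0$ for $1\leq j\leq g/2$, and suppose that
\[
\sum_{j\geq1}\int_0^{L_j}V_{j,1}(L)\,V_{g-j,1}(L)\,L\,dL<V_g .
\]
Then $\kappa-\sum_{j\geq1}\frac{L_j^2}{4\pi^2}\delta_j$ is big.
\end{lemma}

\begin{proof}
Let $\xi_j:\Mbar_{j,1}\times\Mbar_{g-j,1}\to\Mbar_g$ be the gluing map. For a big class $D$ and $t\geq0$, the formula of \cite{BFJ} for the derivative of the volume gives
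\[
\vol(D)-\vol(D-t\delta_j)\leq n\int_0^t\vol\big(\xi_j^*(D-x\delta_j)\big)\,dx ,
\]
see \cite[Lemma 2.3, Remark 2.4]{BGr}. If $D$ is not big this is trivial. Apply it for $j=1,2,\dots$ in turn, with $t=L_j^2/4\pi^2$ and $D=\kappa-\sum_{1\leq k<j}\frac{L_k^2}{4\pi^2}\delta_k$.

Denote classes on the two factors by one and two primes. Then $\xi_j^*\kappa=\kappa'+\kappa''$, while $\xi_j^*\delta_j+\psi'+\psi''$ and $\xi_j^*\delta_k$, $k\neq j$, are effective. So the integrand is at most the volume of the nef class $\kappa'+\kappa''+x(\psi'+\psi'')$, which is its top self-intersection. Multiply by $(2\pi^2)^n/n!$, substitute $x=L^2/4\pi^2$ and sum over $j$ to get
\[
\frac{(2\pi^2)^n}{n!}\vol\Big(\kappa-\sum_{j\geq1}\frac{L_j^2}{4\pi^2}\delta_j\Big)
\geq V_g-\sum_{j\geq1}\int_0^{L_j}V_{j,1}(L)V_{g-j,1}(L)L\,dL>0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{form}
There is an absolute constant $c_0>0$ such that $\lambda-c_0\sum_{j\geq0}w_j^2\delta_j$ is big for all $g\geq3$. Hence there is a Teichm\"uller modular form $F$ with $\ord_jF\geq c_0w_j^2\wt F$ for all $j$.
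\end{proposition}

\begin{proof}
We may take $g$ large. Put $L_j=w_j/2$. By \eqref{expbound} and \eqref{product}, the $j$th integral in Lemma~\ref{big} is at most $Cw_j^2e^{-w_j/2}V_g$. By \eqref{wsum} the lemma applies, so $\kappa-\sum_{j\geq1}(w_j/4\pi)^2\delta_j$ is big. By \cite[Proposition 2.8]{BGr}, the class $\kappa-(w_0/8\pi)^2\delta_0$ is pseudoeffective for large $g$. Adding these two classes and an effective boundary divisor shows that $24\lambda-\sum_{j\geq0}(w_j/8\pi)^2\delta_j$ is big. The form $F$ exists because the big cone is open.
\end{proof}

\subsection{Plumbing}
An \emph{annulus of modulus $m$} in a smooth curve $X$ is a conformally embedded copy of
\[
A_m=\{z=x+iy\mid0<y<m\}/(z\sim z+1)
\]
whose core is not contractible. It has \emph{type} $0$ if the core is non-separating, and type $j$ if the core separates $X$ into pieces of genus $j$ and $g-j$.

Given such an annulus and $\tau\in\mathbb C$ with $h=\im\tau>0$, define $X_\tau$ as follows. Remove all of $A_m$ from $X$ except thin collars of its two ends, and glue in $A_h$, by the identity on the lower collar and by $z\mapsto z+\tau-im$ on the upper collar. Then $X_{im}=X$. This is the usual plumbing family with parameter $q=e^{2\pi i\tau}$. It extends to a family of stable curves over $|q|<1$, on which $\Delta_j$ has equation $q=0$, where $j$ is the type.

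By theorems of Wolpert \cite{WolObt,WolChe}, the line bundle $\kappa$ has a continuous Hermitian metric on $\Mbar_g$ which is smooth on $\cM_g$, where its first Chern form is a multiple of the Weil-Petersson form. On a family with parameter $\tau$ this Chern form is
\begin{equation}\label{chern}
\frac1{\pi^2}\Big(\inf_\mu\int_{X_\tau}|\mu|^2\,dA\Big)\,\frac i2\,d\tau\wedge d\bar\tau .
\end{equation}
Here $dA$ is hyperbolic area, and $\mu$ runs over Beltrami differentials representing the Kodaira-Spencer class of $\partial/\partial\tau$. The infimum is attained by the harmonic representative.

In the next two lemmas $s$ is a non-zero section of $\kappa^N$, and we assume that $t_j:=(\ord_js)/N$ is positive for all $j$. A \emph{peak} of $s$ is a point of $\Mbar_g$ at which $\|s\|$ is maximal. Peaks exist and are smooth curves.

\begin{lemma}\label{test}
If a peak $X$ of $s$ contains an annulus of type $j$ and modulus $m$, then $t_j\leq1/(4m^2)$.
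\end{lemma}

\begin{proof}
Suppose that on the plumbing family the form \eqref{chern} is at most $\Theta(h)\frac i2d\tau\wedge d\bar\tau$, where $\Theta$ is continuous and integrable at infinity. We claim that
\begin{equation}\label{mass}
t_j\leq\int_m^\infty\Theta(h)\,dh .
\end{equation}
Let $u=\frac1N\log\|s\|$, viewed as a function of $\tau$, and choose $\Phi$ with
\[
\Phi'(h)=2\pi\Big(t_j-\int_h^\infty\Theta\Big).
\]
The Poincar\'e-Lelong formula gives $\Delta u\geq-2\pi\Theta$, so $u+\Phi(h)$ is subharmonic on $0<|q|<1$. As $h\to\infty$ we have $u\leq-2\pi t_jh+O(1)$ and $\Phi\leq2\pi t_jh+O(1)$, where the bounds may depend on the family. So $u+\Phi$ is bounded above near $q=0$ and the maximum principle applies. For $h<m$ it gives
\[
u(im)+\Phi(m)\leq\max_{\im\tau=h}u(\tau)+\Phi(h)\leq u(im)+\Phi(h),
\]
because $X_{im}$ is a peak. Hence $\Phi'(m)\leq0$, which is \eqref{mass}.

To find $\Theta$, let $\chi:[0,1]\to\mathbb R$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. The deformation $\partial/\partial\tau$ is realised by the vector field $\chi(y/h)\partial_z$ on $A_h$, so it is represented by a Beltrami differential supported in $A_h$ with $|\mu|=|\chi'(y/h)|/2h$. Write the hyperbolic metric of $X_\tau$ on $A_h$ as $h^{-1}\rho(x,v)|dz|$, where $v=y/h$. Then
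\begin{equation}\label{norm}
\frac1{\pi^2}\int|\mu|^2dA=\frac1{4\pi^2h^3}\int_0^1\!\!\int_0^1\chi'(v)^2\rho(x,v)^2\,dv\,dx .
\end{equation}
Comparison with the complete metric of $A_h$, by the Schwarz lemma, gives $\rho\leq\pi/\sin\pi v$. Letting $\chi'$ approximate $2\sin^2\pi v$, we may take $\Theta(h)=1/(2h^3)$. Now apply \eqref{mass}.
\end{proof}

A separating annulus can be moved until one of its ends is glued to itself. The complete metric of $A_h$ is then a poor bound near that end, and a better one is available.

\begin{lemma}\label{finetest}
If a peak $X$ of $s$ contains an annulus of type $j\geq1$ and modulus $m$, then for every $\eps>0$
\[
t_j\leq\frac{1+\eps}{16m^2}+\frac{C_\eps\,j}{m}.
\]
\end{lemma}

\begin{proof}
Decreasing $m$ by an arbitrarily small amount, we may assume that the annulus is a collar of the boundary of a compact subsurface $Z\subset X$ of genus $j$ with analytic boundary. On the double of $Z$, take the Jenkins-Strebel differential with a single cylinder homotopic to $\partial Z$, see \cite[\S21]{Str}. This cylinder has maximal modulus in its homotopy class, so its modulus is at least $2m$. By uniqueness it is symmetric, with core $\partial Z$.

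Hence $Z$ contains an annulus $A_m$ of type $j$ whose end $y=0$ lies on the critical graph in $Z$. This graph is a spine of $Z$ with all valences at least three, so it has at most $6j-3$ edges. Thus the circle $y=0$ is divided into fewer than $12j$ intervals, which are glued in pairs by maps $z\mapsto\text{const}-z$. We plumb along this annulus. The same gluing is then present at the lower end of $A_h\subset X_\tau$.

The strip $|v|<1$ has hyperbolic density $\rho_0(v)=\pi/(2\cos\frac{\pi v}2)$, and $\int_0^1\rho_0^{-2}dv=2/\pi^2$. Taking $\chi'$ close to a multiple of $\rho_0^{-2}$, fix $\chi$ as in the previous proof with
\[
\int_0^1\chi'^2\rho_0^2\,dv<(1+\eps)\frac{\pi^2}2 .
\]
Let $K>0$, and suppose that $x$ is at distance at least $Kh$ from the endpoints of the intervals. Then the rectangle $(x-Kh,x+Kh)\times(-h,h)$ maps holomorphically to $X_\tau$, its lower half by means of the gluing. So $\rho(x,v)$ is at most the hyperbolic density of $(-K,K)\times(-1,1)$ at $(0,v)$. As $K\to\infty$ this tends to $\rho_0(v)$, uniformly on the support of $\chi'$. Fix $K$, depending only on $\eps$, so that the inner integral in \eqref{norm} is at most $(1+\eps)\pi^2/2$ for all such $x$.

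The remaining values of $x$ have measure at most $24jKh$. For them the inner integral is at most $C_\eps$, since $\rho\leq\pi/\sin\pi v$ and $\chi'$ has compact support in $(0,1)$. So \eqref{mass} applies with
\[
\Theta(h)=\frac{1+\eps}{8h^3}+\frac{C_\eps\,j}{h^2}.\qedhere
\]
\end{proof}

Multiplying a given form by a small power of $F$ places its peaks among surfaces of large systole.

\begin{proposition}\label{peak}
Let $\eps\in(0,1)$ be rational. There is $\sigma>0$ such that the following holds for large $g$. For every Teichm\"uller modular form $f$ there is a surface $X\in\cM_g$ with $\sys X\geq\sigma\log g$, such that every annulus in $X$ of type $j$ and modulus $m$ satisfies
\begin{equation}\label{crude}
12(1-\eps)\frac{\ord_jf}{\wt f}\leq\frac1{4m^2},
\end{equation}
and, if $j\geq1$,
\begin{equation}\label{fine}
12(1-\eps)\frac{\ord_jf}{\wt f}\leq\frac{1+\eps}{16m^2}+\frac{C_\eps\,j}m .
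\end{equation}
\end{proposition}

\begin{proof}
Take $F$ from Proposition~\ref{form}. Choose a product $s$ of powers of $f$ and $F$, of weight $12N$, in which $F$ contributes weight $12\eps N$. Viewed as a section of $\kappa^N$, it has
\[
t_j\geq12(1-\eps)\frac{\ord_jf}{\wt f}+12\eps c_0w_j^2-1
\geq12(1-\eps)\frac{\ord_jf}{\wt f}+\eps c_0\log^2g
\]
for large $g$, by \eqref{wlower}. Let $X$ be a peak of $s$. Lemmas~\ref{test} and~\ref{finetest} give \eqref{crude} and \eqref{fine}.

A shortest closed geodesic on $X$, of length $\ell$, has an embedded open collar of half-width $\ell/4$. Indeed, otherwise it is joined to itself by an essential arc shorter than $\ell/2$, and this arc together with at most half of the geodesic forms a shorter non-contractible loop. The collar has modulus
\[
\frac2\ell\arctan\sinh\frac\ell4\geq\frac c{1+\ell}.
\]
Lemma~\ref{test} now gives $\eps c_0\log^2g\leq C(1+\ell)^2$, which bounds $\ell$ from below as required.
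\end{proof}

\subsection{Graphs in hyperbolic surfaces}\label{graphs}
Let $\sys X\geq10$. Choose a maximal set $V\subset X$ of points at mutual distances at least $1$, and take its Delaunay triangulation, dividing any larger cells by diagonals. The triangles have sides at least $1$ and circumradius at most $1$, so they lie in a fixed compact family of non-degenerate triangles. The $1$-skeleton $G$ is therefore a simple graph of bounded valence, with edges of length at most $2$, and $|V|\asymp g$. A geodesic segment of length $\ell$ meets $O(\ell+1)$ triangles.

For a subgraph $\Gamma\subset G$, let $|\Gamma|$ be its number of edges. If $\Gamma$ is connected, let $\genus\Gamma$ be the genus of its regular neighbourhood in $X$. We will bound the genus from below by Euler's formula. Suppose that a graph $Q$, with $v$ vertices, $e$ edges and no cycle shorter than $k\geq3$, is a minor of $\Gamma$. Then
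\begin{equation}\label{euler}
2\genus\Gamma\geq\Big(1-\frac2k\Big)e-v .
\end{equation}
This is trivial if $Q$ is a forest. Otherwise $Q$ embeds in a closed surface of the same genus as $\Gamma$, and it has at most $2e/k$ complementary regions there.

\begin{lemma}\label{thicken}
A connected subgraph $\Gamma\subset G$ of genus at least $j$, where $1\leq j\leq g/2$, contains a connected subgraph $\Gamma'$ without leaves whose regular neighbourhood has genus $j$ and connected boundary. Moreover, $X$ contains an annulus of type $j$ and modulus at least $c/|\Gamma|$.
\end{lemma}

\begin{proof}
Among connected subgraphs of $\Gamma$ of genus at least $j$, let $\Gamma'$ have the fewest edges. It has no leaves. If its neighbourhood had several boundary components, some edge would have different components on its two sides, and deleting that edge would preserve connectedness and genus. Deleting any non-separating edge lowers the genus by at most one, so the genus is exactly $j$.

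There is an absolute constant $r_0\in(0,1)$ such that the $r_0$-neighbourhood of any subgraph of $G$ is a regular neighbourhood. Put
\begin{equation}\label{phi}
\phi=\min\big(d(\,\cdot\,,\Gamma')/r_0,\ 1\big).
\end{equation}
Then $\{0<\phi<1\}$ is an annulus of type $j$, and $\phi$ tends to $0$ and $1$ at its two ends. By the Dirichlet principle its modulus $m$ satisfies
\begin{equation}\label{dirichlet}
\frac1m\leq\int_X|\nabla\phi|^2\,dA ,
\end{equation}
and the right side is at most $C|\Gamma'|$.
\end{proof}

\begin{lemma}\label{cells}
There is an absolute constant $C_1$ with the following property. If $1\leq M\leq g/2$ and $\sys X\geq C_1\log(g/M)$, then $G$ has a spanning forest consisting of at most $M$ rooted trees, each of depth $O(\log(g/M))$. The simple graph $Q$ whose vertices are these trees, two being adjacent when an edge of $G$ joins them, is connected and has at least $2g$ edges.
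\end{lemma}

\begin{proof}
The unit disks about $V$ cover $X$. So there is $\ell=\log(g/M)+O(1)$ such that every embedded disk of radius $\ell$ contains at least $|V|/M$ vertices. For $C_1$ large, all disks of this radius are embedded. Choose a maximal set $P\subset V$ such that the disks of radius $\ell$ about its points are disjoint. Then $|P|\leq M$. Every vertex is within hyperbolic distance $2\ell$ of $P$, and hence within distance $r=O(\log(g/M))$ of $P$ in the graph $G$. Take a breadth-first forest rooted at $P$.

The graph $Q$ is connected because $G$ is. Add to the forest one edge of $G$ for each edge of $Q$, obtaining a subgraph homotopy equivalent to $Q$. Any other edge of $G$ is completed by a path in this subgraph to a loop with at most $4r+2$ edges. For $C_1$ large, such a loop is shorter than $\sys X$ and hence contractible. So $H_1(Q)$ surjects onto $H_1(X)$, and $Q$ has at least $2g$ edges.
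\end{proof}

Each edge of $Q$ is represented by a path of $O(\log(g/M))$ edges of $G$, which joins two roots through their trees. We call this its \emph{root path}. A subgraph of $Q$ without isolated vertices is a minor of the union of its root paths.

\section{Proofs of the main theorems}\label{proofs}

The lower bounds follow from Lemma~\ref{big}. By Proposition~\ref{peak}, the upper bounds require annuli of large modulus on an arbitrary surface of logarithmic systole. We begin with Theorem~\ref{middle}, where the whole triangulation can be used.

\subsection{The middle divisor}

\begin{proof}[Proof of Theorem~\ref{middle}]
Let $j=\lfloor g/2\rfloor$, so that $w_j\asymp g$. Proposition~\ref{form} gives $\beta_j(g)\geq cg^2$. Given a form $f$, take $X$ from Proposition~\ref{peak} with $\eps=1/2$. The graph $G$ has genus $g$ and $O(g)$ edges. By Lemma~\ref{thicken}, $X$ contains an annulus of type $j$ with $1/m\leq Cg$, and \eqref{crude} gives $\ord_jf\leq Cg^2\wt f$.
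\end{proof}

\subsection{The whole cone}
For smaller $j$ we need a subgraph of genus $j$ much smaller than $G$. The first step below is the ball-growing argument of Awerbuch \cite{Awe}. For related results on minors of logarithmic size, see \cite{FJTW}.

\begin{proposition}\label{annuli}
Let $\sigma>0$. If $g$ is large and $\sys X\geq\sigma\log g$, then for every $0\leq j\leq g/2$ the surface $X$ contains an annulus of type $j$ and modulus at least $c_\sigma/w_j$.
\end{proposition}

\begin{proof}
By Lemma~\ref{thicken}, for $j\geq1$ it is enough to find a connected subgraph $\Gamma\subset G$ with $\genus\Gamma\geq j$ and $|\Gamma|\leq C_\sigma w_j$.

\emph{Step 1: many disjoint handles.} Let $d$ be an absolute bound for the valences of $G$. We have $|G|=3|V|+6g-6\geq(3+2\alpha)|V|$ for an absolute constant $\alpha>0$. After any set of at most $\alpha|V|/d$ vertices is deleted, at least $(3+\alpha)|V|$ edges remain.

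In the remaining graph, pick a vertex and let $N_r$ be the number of vertices in the ball of radius $r$ about it. There is $r=O(\log g)$ with $N_{r+1}\leq(1+\alpha/2d)N_r$, and then at most $\alpha N_r/2$ edges leave the ball of radius $r$. Remove this ball and repeat until nothing is left. At most $\alpha|V|/2$ edges join different balls, so one of the balls spans more than three times as many edges as it has vertices. By \eqref{euler} this ball has positive genus.

The homology of this ball is generated by the fundamental cycles of a breadth-first tree. These are simple cycles with $O(\log g)$ edges, and two of them must have non-zero intersection number. Call their union a \emph{handle}. Applying this repeatedly, each time deleting the vertices of the handles already found, we obtain $H\geq cg/\log g$ pairwise disjoint handles.

Each cycle of a handle is non-separating. One side of its $r_0$-neighbourhood is an annulus of type $0$ and modulus at least $c/\log g$, as in \eqref{dirichlet}. This proves the case $j=0$.

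\emph{Step 2: a subgraph with $O(j\log g)$ edges.} If $j>H$, take $\Gamma=G$. Otherwise, walk once around a spanning tree of $G$. This closed walk has $O(g)$ steps and visits every vertex. Mark one visit to each handle. By averaging, some part of the walk with $O(gj/H)=O(j\log g)$ steps contains $j$ marks. Its union $\Gamma$ with the corresponding $j$ handles is connected and has $O(j\log g)$ edges. The handles are disjoint, so $\genus\Gamma\geq j$. This suffices when $C_1\log(g/j)\geq\sigma\log g$.

\emph{Step 3: the case $C_1\log(g/j)<\sigma\log g$.} If $9j>2g$, then $w_j\asymp g$ and we take $\Gamma=G$. Otherwise apply Lemma~\ref{cells} with $M=j$. The graph $Q$ is connected, with at most $j$ vertices and at least $9j$ edges. So it has a connected spanning subgraph $Q'$ with exactly $9j$ edges. Let $\Gamma$ be the union of their root paths. It is connected and $|\Gamma|=O(j\log(g/j))$. The simple graph $Q'$ is a minor of $\Gamma$, so \eqref{euler} with $k=3$ gives $2\genus\Gamma\geq3j-j$.
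\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
For (i), take $c=c_0$. Then $D$ is the sum of $a(\lambda-c_0\sum w_j^2\delta_j)$ and an effective boundary class, and Proposition~\ref{form} applies.

For (ii), by \eqref{reduce} we must show that $\beta_j(g)\leq Cw_j^2$ for large $g$. Given a form $f$, take $X$ from Proposition~\ref{peak} with $\eps=1/2$, so that $\sigma$ is absolute. Proposition~\ref{annuli} gives an annulus of type $j$ with $1/m\leq Cw_j$, and \eqref{crude} gives $\ord_jf\leq Cw_j^2\wt f$.
\end{proof}

\subsection{The asymptotic constant}
Edge paths and thin neighbourhoods each lose a constant factor. To avoid these losses we build a graph mostly from long geodesic segments which stay far apart.

\begin{proposition}\label{sharpannuli}
Fix $\sigma>0$. Consider a sequence of surfaces $X$ of genus $g\to\infty$ with $\sys X\geq\sigma\log g$, and of integers $j$ such that $R:=\log(g/j)$ satisfies $R\to\infty$ and $R=o(\log g)$. Then $X$ contains an annulus of type $j$ whose modulus $m$ satisfies
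\[
\frac1m\leq\Big(\frac8\pi+o(1)\Big)w_j .
\]
\end{proposition}

\begin{proof}
Put $S=\sqrt R$ and $M=\lceil j/S\rceil$. Since $R=o(\sys X)$, every disk of radius $O(R)$ in $X$ is isometric to a disk in the hyperbolic plane. Fix $\eps\in(0,1)$ and $W>1$.

\emph{Step 1: a geodesic graph.} Choose $M$ points of $X$ independently and uniformly. Join two of them by a geodesic segment, called a \emph{link}, when their distance lies in $[R'-1,R']$. Here $R'$ is chosen so that the expected number of links is $4j$. Then $e^{R'}\asymp jg/M^2$, so $R'=R+\log R+O(1)$.

Call a link \emph{bad} if it comes within distance $S$ of a link with which it shares no endpoint, or if it makes an angle less than $e^{-S/2}$ with another link at a common endpoint. Condition on the endpoints of a link $e$, and let $U$ be its $(S+1)$-neighbourhood, which has area $O(Re^S)$. By invariance of the Liouville measure, the links among the other $M-2$ points have expected total length at most $4jR'\area(U)/\area(X)$ inside $U$. A link which comes within $S$ of $e$ has length at least $1$ inside $U$. So the first event has probability $O(R^2e^{S-R})=o(1)$. The second has probability $O(e^{-S/2}j/M)=o(1)$.

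Hence some outcome has at least $3j$ links which are not bad. Keep exactly $E=\lceil(2+\eps)j\rceil$ of them, and let $Q_0$ be the graph which they form. If two geodesics meet at an angle $\vartheta\leq\pi/2$, then a point on one at distance $r$ from the intersection is at distance $\operatorname{arcsinh}(\sinh r\sin\vartheta)$ from the other. For large $R$ we therefore have:
\begin{itemize}
\item[($*$)] If points on distinct links of $Q_0$ are less than $S/3$ apart, then both are at distance less than $S$ from a common endpoint of these links.
\end{itemize}

The girth of $Q_0$ tends to infinity. Indeed, a non-contractible cycle has at least $\sys X/R'$ links. A contractible cycle with $k$ links lifts to a geodesic $k$-gon in the hyperbolic plane. The midpoint of a side of such a polygon is within distance $k$ of another side, so $k\geq S/3$ by ($*$).

\emph{Step 2: a connected subgraph of a triangulation.} From each end of each link remove a segment of length between $S$ and $S+1$, leaving a \emph{middle part} of integer length. Divide the middle parts into unit segments. By ($*$) the division points are at mutual distances at least $1$, so we may choose the set $V$ of \S\ref{graphs} to contain them. The closed disk having one of the unit segments as a diameter contains no further point of $V$. So the unit segments are Delaunay edges, and the middle parts are subgraphs of $G$.

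For each vertex $p$ of $Q_0$ choose a vertex $v_p$ of a triangle containing $p$. Replace each removed segment ending at $p$ by a path in $G$ from $v_p$ to the middle part, with $O(S)$ edges, which stays within distance $2$ of that segment. Together with the middle parts, these paths form a subgraph $\Gamma_0\subset G$. Delete one central edge from each middle part. By ($*$), what remains of $\Gamma_0$ has exactly one component for each vertex of $Q_0$. So $Q_0$ is a minor of $\Gamma_0$.

Next apply Lemma~\ref{cells} with our value of $M$. Let $\Gamma_1$ consist of the root paths of a spanning tree of $Q$, together with the path from each $v_p$ to the root of its tree. Then $\Gamma_1$ is connected and $|\Gamma_1|=O(MR)$. So $\Gamma=\Gamma_0\cup\Gamma_1$ is connected, and by \eqref{euler}
\[
2\genus\Gamma\geq(1-o(1))E-M\geq2j .
\]
The number of edges of $\Gamma$ outside the middle parts is $O(ES+MR)=O(jS)$. Take $\Gamma'\subset\Gamma$ from Lemma~\ref{thicken}, and define $\phi$ by \eqref{phi}.

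\emph{Step 3: widening the annulus.} Call an edge of a middle part \emph{clear} if it contains no endpoint of that part, and every edge of $\Gamma$ within distance $W+1$ of it lies in the same middle part. Distinct middle parts are at least $S/3>2W+2$ apart, and an edge of $G$ has $O_W(1)$ edges within distance $W+1$. Hence only $O_W(jS)$ edges of $\Gamma$ are not clear, and the clear edges form $O_W(jS)$ maximal runs. All vertices of a run have valence two in $\Gamma$. Since $\Gamma'$ has no leaves, it contains either all or none of the edges of a run.

Consider a run contained in $\Gamma'$, of length $\ell\geq3$. Use Fermi coordinates $(x,y)$, where $x$ is arc length along the run and $y$ is signed distance from it. The rectangles $[0,\ell]\times[-W,W]$ belonging to different runs are embedded and disjoint, and on each of them $\phi=\min(|y|/r_0,1)$. With $\theta(y)=\arctan\sinh y$, the coordinates $(x,\theta)$ are conformal. Redefine
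\[
\phi=|\theta(y)|/\theta(W)\qquad\text{on }[1,\ell-1]\times[-W,W].
\]
This has Dirichlet energy $2/\theta(W)$ per unit length. Over $[0,1]$ and $[\ell-1,\ell]$, use a fixed Lipschitz interpolation which vanishes exactly on $y=0$, and for which the half-width of $\{\phi<1\}$ varies continuously from $r_0$ to $W$. This has energy $O_W(1)$.

After all such runs are treated, $\{0<\phi<1\}$ is still an annulus of type $j$, since strips in the neighbourhood of $\Gamma'$ have only been widened. The middle parts have total length at most $ER'$. So \eqref{dirichlet} gives
\[
\frac1m\leq\frac{2ER'}{\theta(W)}+O_W(jS)=\Big(\frac{2(2+\eps)}{\theta(W)}+o(1)\Big)jR .
\]
Finally, $jR=w_j$, the parameters $\eps$ and $W$ were arbitrary, and $\theta(W)\to\pi/2$ as $W\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{constant}]
For (i), put $L_j=(4-2\eps)w_j$ when $1/\eta\leq j\leq\eta g$, and $L_j=0$ otherwise. For $j$ in this range $L_j\geq j$. Since $V_{j,1}(L)$ has non-negative coefficients and degree less than $6j$, \eqref{expbound} gives
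\[
V_{j,1}(L_j)\leq(L_j/j)^{6j}\,V_{j,1}(j)\leq\big(4\log(g/j)\big)^{6j}e^{j/2}V_{j,1}\leq e^{\eps w_j/4}V_{j,1},
\]
provided that $\eta$ is small. We may also assume that $\eta\leq\eps/4$. Using \eqref{expbound} for $V_{g-j,1}$, and then \eqref{product},
\begin{align*}
\frac1{V_g}\int_0^{L_j}V_{j,1}(L)V_{g-j,1}(L)L\,dL
&\leq Cw_j^2\exp\Big(\big(\tfrac\eps4+(2-\eps)-(2-\tfrac1j)\big)w_j\Big)\\
&\leq Cw_j^2e^{-\eps w_j/2}.
\end{align*}
By \eqref{wsum} and Lemma~\ref{big}, $\kappa-\sum\frac{L_j^2}{4\pi^2}\delta_j$ is big for large $g$. In the stated range $L_j^2\geq16(1-\eps)w_j^2$. Adding an effective boundary divisor and dividing by $12$ proves (i).

If (ii) fails for every $\eta$, then there is a sequence of pairs $(g,j)$ as in Proposition~\ref{sharpannuli}, and of forms $f$, with
\[
\frac{\ord_jf}{\wt f}>\frac{1+\eps}{3\pi^2}\,w_j^2 .
\]
Choose a rational $\eps'\in(0,1)$ with $(1+\eps')/(1-\eps')<1+\eps$, and take $X$ from Proposition~\ref{peak} with $\eps'$ in place of $\eps$. Apply \eqref{fine} to the annulus of Proposition~\ref{sharpannuli}. Since $j=o(w_j)$,
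\[
12(1-\eps')\frac{\ord_jf}{\wt f}\leq\frac{1+\eps'}{16}\cdot\frac{64}{\pi^2}\,w_j^2+o(w_j^2),
\]
which is a contradiction. Both parts remain true when $\eta$ is decreased, so one value of $\eta$ serves for both.
\end{proof}

\section{Divisor and curve calculations}\label{calc}

In this section we apply Theorem~\ref{cone} to the Brill-Noether divisors and to families of curves.

\subsection{Brill-Noether divisors}
When $g+1$ is composite, the Brill-Noether divisors have class proportional to
\[
(g+3)\lambda-\frac{g+1}6\delta_0-\sum_{j\geq1}j(g-j)\delta_j ,
\]
see \cite{HMu,EHa}. For this class and $j\geq1$, Theorem~\ref{cone} gives
\[
\frac{b_j}{a\,\beta_j(g)}\asymp\frac1{j\log^2(g/j)} .
\]
So these divisors fall short of the greatest possible vanishing by a factor of order $\log^2g$ along $\Delta_1$, and by a factor of order $g$ along $\Delta_{\lfloor g/2\rfloor}$.

\subsection{The size of the cone}
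Consider the cross-section of the pseudoeffective cone given by $a=1$ and $b_j\geq0$ for all $j$. By Theorem~\ref{cone}, its Lebesgue measure in the coordinates $b_j$ is $e^{O(g)}\prod_jw_j^2$. Since $\log2\leq\log(g/j)\leq g/j$ and $\prod_{1\leq j\leq g/2}(g/j)=e^{O(g)}$, this measure is
\[
e^{O(g)}\big(\lfloor g/2\rfloor!\big)^2=g^{g}e^{O(g)} .
\]

\subsection{Moving curves}
By \cite{BDPP}, the dual of the pseudoeffective cone is the closed cone generated by curves whose deformations cover a dense subset of $\Mbar_g$.

\begin{corollary}\label{curves}
There are absolute constants $c,C>0$ such that the following hold for all $g\geq3$.
\begin{enumerate}
\item[(i)] There is a divisor in $\Mbar_g$ such that every complete irreducible curve $B\to\Mbar_g$ whose image is not contained in it satisfies
\[
\lambda\cdot B\geq c\sum_jw_j^2\,(\delta_j\cdot B).
\]
\item[(ii)] Every numerical curve class $B$ with $\delta_j\cdot B\geq0$ for all $j$ and
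\[
\lambda\cdot B\geq C\sum_jw_j^2\,(\delta_j\cdot B)
\]
lies in the closed cone of moving curves.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take the zero divisor of the form $F$ of Proposition~\ref{form}, which contains the boundary. For (ii), Theorem~\ref{cone}(ii) shows that $D\cdot B\geq0$ for every pseudoeffective class $D$.
\end{proof}

For example, a complete one-parameter family which contains a general curve of genus $g$ and a curve in $\Delta_{\lfloor g/2\rfloor}$ has Hodge degree at least $cg^2$.

\begin{thebibliography}{99}

\bibitem{ACo} E. Arbarello and M. Cornalba, \emph{The Picard groups of the moduli spaces of curves}, Topology \textbf{26} (1987), 153--171.

\bibitem{Awe} B. Awerbuch, \emph{Complexity of network synchronization}, J. ACM \textbf{32} (1985), 804--823.

\bibitem{BGr} B. Bakker and S. Grushevsky, \emph{The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$}, arXiv:2612.02343.

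\bibitem{BPS} F. Balacheff, H. Parlier and S. Sabourau, \emph{Short loop decompositions of surfaces and the geometry of Jacobians}, Geom. Funct. Anal. \textbf{22} (2012), 37--73.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem{BSa} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem{CFM} D. Chen, G. Farkas and I. Morrison, \emph{Effective divisors on moduli spaces of curves and abelian varieties}, in A celebration of algebraic geometry, Clay Math. Proc. \textbf{18} (2013), 131--169.

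\bibitem{EHa} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem{FJTW} S. Fiorini, G. Joret, D. O. Theis and D. R. Wood, \emph{Small minors in dense graphs}, European J. Combin. \textbf{33} (2012), 1226--1245.

\bibitem{HMo} J. Harris and I. Morrison, \emph{Slopes of effective divisors on the moduli space of stable curves}, Invent. Math. \textbf{99} (1990), 321--355.

\bibitem{HMu} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--86.

\bibitem{MirWei} M. Mirzakhani, \emph{Weil-Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. \textbf{20} (2007), 1--23.

\bibitem{MirGro} M. Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013), 267--300.

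\bibitem{MZo} M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. \textbf{25} (2015), 1258--1289.

\bibitem{NWX} X. Nie, Y. Wu and Y. Xue, \emph{Large genus asymptotics for lengths of separating closed geodesics on random surfaces}, J. Topol. \textbf{16} (2023), 106--175.

\bibitem{Sab} S. Sabourau, \emph{Asymptotic bounds for separating systoles on surfaces}, Comment. Math. Helv. \textbf{83} (2008), 35--54.

\bibitem{Str} K. Strebel, \emph{Quadratic differentials}, Springer, Berlin, 1984.

\bibitem{Tai} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982), 425--439.

\bibitem{WolObt} S. Wolpert, \emph{On obtaining a positive line bundle from the Weil-Petersson class}, Amer. J. Math. \textbf{107} (1985), 1485--1507.

\bibitem{WolChe} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986), 119--145.

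\end{thebibliography}

\end{document}
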